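\documentclass{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Xn}{X^{[n]}}
\newcommand{\la}{\lambda}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fq}{\mathfrak q}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\CH}{{\rm CH}}
\newcommand{\ch}{{\rm ch}}
\newcommand{\pr}{{\rm pr}}
\newcommand{\Av}{{\rm Av}}
\newcommand{\vac}{|0\rangle}

\begin{document}
\title[Hilbert schemes and non-orientable coverings]
{Hilbert schemes of points on arbitrary surfaces and non-orientable
coverings}
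\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The cup product on the Hilbert scheme of $n$ points on an arbitrary
smooth projective surface is computed in closed form. The cohomology
ring is identified with a convolution algebra built from the perfect
matchings of $2n$ points. Its product is a sum over closed
$2$-manifolds, in which the sphere, the projective plane, the Klein
bottle and the torus have weights $1$, $-K$, $K^2$ and $-K^2-c_2$,
and all others have weight zero. This extends the theorem of Lehn and
Sorger to surfaces with nontrivial canonical class, and it also holds
for Chow motives. As an application, three generating functions of
intersection numbers are shown to be powers of Euler's product.
\end{abstract}

\maketitle

\section{\bf Introduction}

The Heisenberg algebra of Nakajima and Grojnowski \cite{Na1, Gro}
describes the cohomology of the Hilbert schemes $\Xn$ of points on a
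surface $X$ as a vector space, and the work of Lehn \cite{Le} opened
the way to the cup product. When the canonical class $K_X$ vanishes,
the ring structure turned out to be governed by finite groups. For
the affine plane it comes from the class algebra of the symmetric
group $S_n$ \cite{LS1, Vas}. For the minimal resolution of
$\C^2/\Gamma$, with $\Gamma\subset SL_2(\C)$ cyclic, Qin and Wang
\cite{QW} obtained it from the class algebra of a wreath product. For
a projective surface with numerically trivial canonical class, Lehn
and Sorger \cite{LS2} gave a closed formula for the cup product as a
sum over permutations. Fantechi and G\"ottsche \cite{FG} identified
the result with the orbifold cohomology ring of the symmetric product,
as predicted by Ruan. Motivic versions for abelian and K3 surfaces
are given in \cite{FTV, FT}.

For a general surface the known descriptions are less explicit. Li,
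Qin and Wang \cite{LQW1, LQW2} found ring generators and the universal
shape of the structure constants. Costello and Grojnowski \cite{CG}
described the multiplication operators as integrals of motion of a
Calogero-Sutherland system. Li and Qin \cite{LQ} proved, for simply
connected $X$, that the ring differs from the orbifold cohomology ring
by sums of Gromov-Witten invariants. Recently Mozgovoy \cite{Mo} has
related the cup product to the polynomials of Goulden and Jackson
\cite{GJ1}. These are defined through Jack polynomials, and their
combinatorial meaning is the subject of the open $b$-conjecture. As
far as we know, no formula of Lehn-Sorger type has been available for
$K_X\ne 0$. An obstacle is visible already for $n=2$. The square of
the boundary divisor contains a term with $K_X$ supported on that
divisor, whereas a product of two transpositions is never a
transposition.

The purpose of this paper is to give such a formula for every smooth
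projective surface. The obstacle disappears when permutations of $n$
points are replaced by perfect matchings of $2n$ points. Indeed, any
two of the three matchings of four points differ by a transposition.

Here is the construction. Two matchings $m,m'$ cut $\{1,\ldots,2n\}$
into a set $L(m,m')$ of loops, and we put
$$
\cA_n(X)=\Big(\bigoplus_{m,m'}H^*\big(X^{L(m,m')}\big)\Big)^{S_{2n}}.
$$
Three matchings, with a disc glued along every loop of each of the
three pairs, form a closed $2$-manifold. It is a branched covering of
a triangle and need not be orientable. We multiply elements of
$\cA_n(X)$ like matrices. Each triple of matchings contributes a
pull-back and a push-forward along diagonals, and each component of
its $2$-manifold contributes a weight:
$$
\begin{array}{c|c|c|c|c}
\text{sphere}&\text{projective plane}&\text{Klein bottle}&
\text{torus}&\text{any other}\\ \hline
1&-K_X&K_X^2&-K_X^2-c_2(X)&0
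\end{array}
$$
Our main result, Theorem~\ref{th:main}, is that an explicit map
defined by the Heisenberg operators is an isomorphism of graded rings
$$H^*(\Xn)\cong\cA_n(X).$$
The same map is an isomorphism of algebra objects in the category of
Chow motives, so it also computes the Chow ring of $\Xn$. For $K_X=0$
only orientable manifolds contribute and we recover \cite{LS2}. For
every $X$ the structure constants are nonnegative integers, up to
explicit signs and the above weights (Proposition~\ref{prop:int}).
This extends the positivity and integrality pointed out in \cite{QW}.

The proof has two parts. The first reduces the theorem to toric
surfaces. It follows the method of Ellingsrud, G\"ottsche and Lehn
\cite{EGL}, which was applied to Chow rings in \cite{Vo, NOY}. The
second concerns the affine plane with torus weights $t_1,t_2$. There
the structure constants are the Goulden-Jackson polynomials, by the
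known relation with Jack polynomials \cite{Na2, LQW3} (cf. \cite{Mo}).
They count branched coverings on the three lines
$$(t_1+t_2)(t_1+2t_2)(2t_1+t_2)=0,$$
where Jack polynomials become Schur or zonal polynomials. The use of
these special values and of the symmetry in $t_1,t_2$ to control low
genus is familiar in map enumeration (cf. \cite{LC}). The key point
is that this cubic becomes a characteristic class of degree three,
which vanishes on every surface. We do not obtain a counting formula
for general weights $t_1,t_2$, and the $b$-conjecture is not settled
here; see Remark~\ref{rem:b}.

The sections are arranged as follows. Section~\ref{sec:taut} studies
tautological classes and gives the reduction to toric surfaces.
Section~\ref{sec:alg} defines the algebra $\cA_n(X)$ and the maps
relating it to $H^*(\Xn)$. Section~\ref{sec:isom} proves the ring
isomorphism. Section~\ref{sec:inter} computes the triple intersection
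numbers of the strata of $\Xn$ and evaluates three of their generating
functions as infinite products.

\section{\bf Tautological classes on Hilbert schemes}
\label{sec:taut}

\subsection{The Heisenberg operators}

Cohomology and Chow groups have rational coefficients. A {\em surface}
is a smooth projective complex surface $X$ which is either connected
or toric. Toric surfaces are allowed to be disconnected. We write
$c_1=-K_X$ and $c_2$ for the Chern classes of $X$. If $X$ is toric,
then $T=(\C^*)^2$ acts with finitely many fixed points on any product
of Hilbert schemes of $X$. The cohomology of such a product is
therefore even and coincides with its Chow ring.

For $k>0$ and $\alpha\in H^*(X)$, let
$\fq_k(\alpha):H^*(\Xn)\to H^*(X^{[n+k]})$ be Nakajima's creation
operator, which adds a subscheme of length $k$ supported at one point.
A {\em weighted set} is a finite set $L$ with a positive integer $k_i$
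attached to each $i\in L$. Its {\em type} is the partition formed by
the $k_i$. Bijections of weighted sets are required to preserve
weights. If $\sum_i k_i=n$, we have the map
$$
\fa_L:H^*(X^L)\to H^*(\Xn),\qquad
\fa_L(\otimes_i\alpha_i)=\prod_{i\in L}\fq_{k_i}(\alpha_i)\vac .
$$
The images of these maps span $H^*(\Xn)$. For classes
$\alpha_i,\beta_j$ of even degree, the Heisenberg relations
\cite{Na1, Gro, ES} give
\begin{equation}\label{eq:pair}
\int_{\Xn}\fa_L(\otimes\alpha_i)\,\fa_{L'}(\otimes\beta_j)
=(-1)^{n-|L|}\Big(\prod_{i\in L}k_i\Big)
\sum_{g:L\overset{\sim}{\to}L'}\ \prod_{i\in L}\int_X\alpha_i\beta_{g(i)}.
\end{equation}

The nested Hilbert scheme $X^{[n,n+1]}$ is smooth and carries the maps
$$
\psi:X^{[n,n+1]}\to X^{[n+1]},\qquad
\sigma=(\phi,\rho):X^{[n,n+1]}\to\Xn\times X.
$$
Let $\mathcal L$ be the kernel of
$\psi^*\cO^{[n+1]}\to\phi^*\cO^{[n]}$, and put $y=c_1(\mathcal L)$.
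Then $\fq_1(\alpha)=\psi_*(\phi^*(-)\cdot\rho^*\alpha)$. The operator
$\mathfrak r=\psi_*(y\cdot\phi^*(-))$ is the commutator of the cup
product by $c_1(\cO^{[n]})$ with $\fq_1(1)$. By Lehn's theorem
\cite{Le},
\begin{equation}\label{eq:lehn}
\fq_{k+1}(\alpha)=-\frac1k\,[\mathfrak r,\fq_k(\alpha)].
\end{equation}

Both $\fq_1$ and $\mathfrak r$ are algebraic correspondences, and we
use (\ref{eq:lehn}) to define $\fq_k$ on Chow groups. Composing the
$\fq_{k_i}$ and averaging over all orderings of $L$, we obtain a class
$$\gamma_L\in\CH^*(\Xn\times X^L)$$
which induces $\fa_L$ in cohomology. It is compatible with bijections
of weighted sets. It is a linear combination of compositions of
$\fq_1$ and $\mathfrak r$, with coefficients independent of $X$.

\subsection{Tautological classes and universal classes}

Let $\cI_n$ be the universal ideal sheaf on $\Xn\times X$, and let
$I,J$ be finite sets. On $\Xn\times X^{I\sqcup J}$ consider the
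pull-backs, by all the projections, of the classes $\ch_k(\cI_n)$, of
the diagonal $\Delta\subset X\times X$, and of $c_1,c_2$. Take a
polynomial in these classes with rational coefficients independent of
$X$, and push it forward to $\Xn\times X^I$. A finite sum of such
expressions is called a {\em tautological class}. Thus a tautological
class is a formula which can be evaluated in $\CH^*(\Xn\times X^I)$
for every surface.

Tautological classes are closed under sums and products. They are also
closed under pull-back and push-forward along projections and
diagonals between powers of $X$. When $n=0$ we call them
{\em universal classes} on $X^I$.

For $z\in\CH^*(\Xn\times X^I)$ and $v\in\CH^*(\Xn\times X^J)$, let
$\langle z,v\rangle\in\CH^*(X^{I\sqcup J})$ be the push-forward of
$zv$ along $\Xn$.

\begin{lemma}\label{lem:egl}
If $v$ is a tautological class on $\Xn\times X^I$, then its
push-forward to $X^I$ and the classes $\langle\gamma_L,v\rangle$ are
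universal.
\end{lemma}

\begin{proof}
We use two facts from \cite[Sect.~1]{EGL}. On $X^{[n-1,n]}\times X$
there is an exact sequence
$$
0\to(\psi\times{\rm id})^*\cI_n\to(\phi\times{\rm id})^*\cI_{n-1}
\to\mathcal L\otimes(\rho\times{\rm id})^*\cO_\Delta\to0 ,
$$
and $\sigma_*(y^j)=(-1)^jc_j(-\cI_{n-1})$. The second formula holds in
the Chow ring. Indeed, for a two-term locally free resolution
$A\to B$ of $\cI_{n-1}$, the scheme $X^{[n-1,n]}=\PP(\cI_{n-1})$ is
the zero locus of a regular section of $A^\vee(1)$ on $\PP(B)$.

By Grothendieck-Riemann-Roch,
$\ch(\cO_\Delta)=\Delta_*({\rm td}(X)^{-1})$. So the exact sequence
writes $\psi^*v$ as a polynomial in $y$ whose coefficients are
pull-backs by $\sigma$ of tautological classes. By the projection
formula, $\sigma_*(y^j\psi^*v)$ is tautological on
$X^{[n-1]}\times X\times X^I$ for every $j\ge0$.

In particular, the transposes of $\fq_1$ and $\mathfrak r$ preserve
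tautological classes, and hence $\langle\gamma_L,v\rangle$ is
universal. Since $\psi$ is generically finite of degree $n$, the
push-forward of $v$ to $X^I$ equals that of $\frac1n\sigma_*\psi^*v$.
Induction on $n$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:detect}
A universal class on $X^I$ which vanishes for all toric surfaces
vanishes in $\CH^*(X^I)$ for all surfaces.
\end{lemma}

\begin{proof}
Let $R$ be the vector space with basis the symbols $1,c_1,c_1^2,c_2$.
For a partition $\pi$ of the set $I$, let $\Delta_\pi:X^\pi\to X^I$ be
the diagonal. Using the projection formula and
$\Delta^*\Delta_*1=c_2$, we can write the given class as
$$
\sum_\pi\Delta_{\pi*}P_\pi,\qquad
P_\pi\in\Q[y_1,y_2]\otimes R^{\otimes\pi}.
$$
Here the $P_\pi$ do not depend on $X$, and they are evaluated at
$y_1=\int_Xc_1^2$ and $y_2=\int_Xc_2$. We show that they all vanish.

Otherwise, choose $\pi$ with $P_\pi\ne0$ having as many blocks as
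possible. Put $Y=\PP^2\sqcup(\PP^1\times\PP^1)$. The two components of
$Y$ have Chern numbers $(9,3)$ and $(8,4)$, so $R\to H^*(Y)$ is
injective. Let
$$X=X_0\sqcup\bigsqcup_{B\in\pi}Y_B,$$
where each $Y_B$ is a copy of $Y$, and $X_0$ is any disjoint union of
copies of $\PP^2$ and $\PP^1\times\PP^1$. Restrict our class to the
open and closed subset $\prod_{B\in\pi}(Y_B)^B$ of $X^I$. Only the
refinements of $\pi$ can contribute, so only $\pi$ itself does. Since
$\Delta_{\pi*}$ is injective, $P_\pi(y_1,y_2)=0$ in $R^{\otimes\pi}$.
As $X_0$ varies, $(y_1,y_2)$ runs over a Zariski dense subset of the
plane. Hence $P_\pi=0$, a contradiction.
\end{proof}

\subsection{Reduction to toric surfaces}

\begin{lemma}\label{lem:diag}
There are finitely many finite sets $J_s$ and tautological classes
$u_s,v_s$ on $\Xn\times X^{J_s}$ such that, for every surface, the
diagonal of $\Xn$ is the composition of correspondences
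$\sum_su_s\circ v_s^t$ in $\CH^*(\Xn\times\Xn)$.
\end{lemma}

\begin{proof}
Let $p:\Xn\times\Xn\times X\to\Xn\times\Xn$ be the projection, and let
$\cI,\cI'$ be the two universal ideal sheaves. Put
$$\mathcal E=Rp_*\cO-Rp_*R\mathcal Hom(\cI,\cI').$$
We claim that $c_{2n}(\mathcal E)$ is the class of the diagonal. The
lemma then follows by writing $c_{2n}$ as a polynomial in the $\ch_k$
and applying Grothendieck-Riemann-Roch to $p$.

For connected $X$, Gholampour and Thomas \cite{GT} proved that the
virtual cycle of the nested Hilbert scheme in
$X^{[n_1]}\times X^{[n_2]}$ pushes forward to
$c_{n_1+n_2}(\mathcal E)$ in the Chow group. For $n_1=n_2=n$ the
nested scheme is the diagonal. It is smooth of the virtual dimension
$2n$, so the claim follows.

For toric $X$ we compare equivariant classes at a fixed point
$(\xi,\xi')$. The fiber of $\mathcal E$ is the sum over $x\in X^T$ of
the terms $\chi(\cO,\cO)-\chi(I_x,I'_x)$, computed on the toric chart
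$\C^2$ around $x$. Each term is a genuine representation \cite{CO},
and their total dimension is $2n$. If $\xi=\xi'$, their sum is the
tangent space of $\Xn$.

If $\xi\ne\xi'$, then $I_x\not\subset I'_x$ for some $x$, so
${\rm Hom}(I_x,I'_x)^T=0$. Moreover ${\rm Ext}^2(I_x,I'_x)=0$, since
$I_x$ has projective dimension at most one. Hence the term at $x$
contains the trivial character, and $c_{2n}(\mathcal E)$ restricts to
zero. The claim follows, because restriction to the fixed points is
injective.
\end{proof}

\begin{proposition}\label{prop:reduce}
\begin{enumerate}
\item[{\rm (i)}] The classes $\gamma_L$ are tautological.
\item[{\rm (ii)}] A tautological class on $\Xn\times X^I$ which
vanishes for all toric surfaces vanishes in $\CH^*(\Xn\times X^I)$ for
all surfaces.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:diag}, every $z\in\CH^*(\Xn\times X^I)$ satisfies
$$z=\sum_s\pr_*\big(u_s\cdot\langle z,v_s\rangle\big),$$
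where $\pr$ forgets the factor $X^{J_s}$. If $z=\gamma_L$, the classes
$\langle z,v_s\rangle$ are universal by Lemma~\ref{lem:egl}. This
proves (i). If $z$ is as in (ii), they are again universal by
Lemma~\ref{lem:egl}, and they vanish for toric surfaces. So they are
zero by Lemma~\ref{lem:detect}.
\end{proof}

\section{\bf The algebra of matchings}
\label{sec:alg}

\subsection{Matchings and closed $2$-manifolds}

A {\em matching} is a partition of $\{1,\ldots,2n\}$ into $n$ pairs,
regarded as the edges of a graph. The union of two matchings $m,m'$ is
a disjoint union of cycles of even length, which we call {\em loops}.
A loop with $2k$ vertices has weight $k$. The loops form a weighted
set $L(m,m')$ of total weight $n$, and we put $\ell(m,m')=|L(m,m')|$.

The automorphisms of a loop which preserve both matchings act simply
transitively on its $2k$ vertices. Consequently:
\begin{equation}\label{eq:stab}
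\begin{gathered}
\text{each bijection $L(m,m')\to L(\bar m,\bar m')$ is induced by
exactly}\\
\text{$\textstyle\prod_i2k_i$ elements of $S_{2n}$ carrying $(m,m')$
to $(\bar m,\bar m')$.}
\end{gathered}
\end{equation}

Three matchings ${\bf m}=(m_1,m_2,m_3)$ form a trivalent graph. Gluing
a disc along each loop of $(m_1,m_2)$, $(m_2,m_3)$ and $(m_1,m_3)$
gives a closed $2$-manifold $S({\bf m})$. The {\em type} of ${\bf m}$
is the triple $(\la,\mu,\nu)$ of the types of these three sets of
loops. We call ${\bf m}$ connected if $S({\bf m})$ is connected.

A component $C$ of $S({\bf m})$ is orientable if and only if its graph
is bipartite. If $C$ has $2n_C$ vertices and $f_C$ discs, then its
Euler genus is
\begin{equation}\label{eq:genus}
d(C)=2-\chi(C)=n_C+2-f_C.
\end{equation}
We define the {\em weight} $w(C)\in\Q[c_1,c_2]$ by
\begin{equation}\label{eq:weight}
w(C)=\begin{cases}
(-c_1^2-c_2)^{d(C)/2}&\text{if $C$ is orientable,}\\
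c_1^{\,d(C)}&\text{if $C$ is not orientable.}
\end{cases}
\end{equation}
On a surface $X$ it vanishes for $d(C)>2$, and it takes the values
listed in the Introduction.

\subsection{The convolution product}

Put
$$\widetilde\cA_n(X)=\bigoplus_{m,m'}H^*\big(X^{L(m,m')}\big),$$
where the degree of each summand is raised by $2(n-\ell(m,m'))$. We
write $f(m,m')$ for the components of an element $f$. The group
$S_{2n}$ acts by permuting the summands and the factors. Let $\Av$ be
the averaging operator, and let $\cA_n(X)$ be its image, the space of
invariants.

For a triple ${\bf m}$, let $\pi({\bf m})$ be the set of components of
$S({\bf m})$. Every loop lies in one component, so we have the
diagonal embeddings
$$
X^{L(m_1,m_2)}\times X^{L(m_2,m_3)}
\overset{\iota}{\longleftarrow}X^{\pi({\bf m})}
\overset{\kappa}{\longrightarrow}X^{L(m_1,m_3)}.
$$
For $f,g\in\widetilde\cA_n(X)$ put
$$
M_{\bf m}(f,g)=\kappa_*\Big(\iota^*\big(f(m_1,m_2)\times g(m_2,m_3)\big)
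\cdot\prod_{C\in\pi({\bf m})}\pr_C^*\,w(C)\Big),
$$
and define
\begin{equation}\label{eq:prod}
(f\star g)(m_1,m_3)=\sum_{m_2}
\Big(-\frac12\Big)^{\ell(m_1,m_3)-|\pi({\bf m})|}M_{\bf m}(f,g).
\end{equation}
This product is $S_{2n}$-equivariant, and it respects the grading by
(\ref{eq:genus}). Its unit has the components $1$ for $m=m'$ and $0$
otherwise. Its associativity and graded commutativity on $\cA_n(X)$
will follow from Theorem~\ref{th:main}.

All the maps above are algebraic correspondences. So the same
definitions give a Chow motive with a product,
$$
\mathfrak A_n(X)=\Big(\bigoplus_{m,m'}
\mathfrak h\big(X^{L(m,m')}\big)\big(\ell(m,m')-n\big)\Big)^{S_{2n}}.
$$

The denominators in (\ref{eq:prod}) cancel on invariant elements.

\begin{proposition}\label{prop:int}
For $f,g\in\cA_n(X)$, the class $(f\star g)(m_1,m_3)$ is a linear
combination of the classes
$(-1)^{\ell(m_1,m_3)-|\pi({\bf m})|}M_{\bf m}(f,g)$, with nonnegative
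integer coefficients independent of $X$, $f$ and $g$.
\end{proposition}

\begin{proof}
For each loop of $(m_1,m_3)$ choose a nontrivial involution of its
vertices preserving $m_1$ and $m_3$. These involutions generate a
group $G$ of order $2^{\ell(m_1,m_3)}$ which acts trivially on
$L(m_1,m_3)$. As $f$ and $g$ are invariant, the summand in
(\ref{eq:prod}) depends only on the $G$-orbit of $m_2$.

An element of $G$ which fixes $m_2$ preserves each component of
$S({\bf m})$. If it fixes one vertex of a component, it fixes all of
them. So on each component it involves either all the chosen
involutions or none. Hence the stabilizer of $m_2$ has order dividing
$2^{|\pi({\bf m})|}$, and the size of the orbit is divisible by
$2^{\ell(m_1,m_3)-|\pi({\bf m})|}$.
\end{proof}

\subsection{The maps $\Phi$ and $\Psi$}

Let $\fa_L^t:H^*(\Xn)\to H^*(X^L)$ be the map induced by the transpose
of $\gamma_L$. We define $\Phi:H^*(\Xn)\to\cA_n(X)$ and
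$\Psi:\widetilde\cA_n(X)\to H^*(\Xn)$ by
\begin{align}
\Phi(x)(m,m')&=(-1)^{n-\ell(m,m')}\,\fa^t_{L(m,m')}(x),\label{eq:Phi}\\
\Psi(f)&=\frac1{(2n)!}\sum_{m,m'}2^{\ell(m,m')}\,
\fa_{L(m,m')}\big(f(m,m')\big).\label{eq:Psi}
\end{align}
Both maps preserve degrees, and both are given by algebraic
correspondences. By (\ref{eq:pair}), for classes $\alpha_i$ of even
degree we have
\begin{equation}\label{eq:Phia}
\Phi\big(\fa_L(\otimes\alpha_i)\big)(m,m')=\Big(\prod_{i\in L}k_i\Big)
\sum_{g:L(m,m')\overset{\sim}{\to}L}\ \bigotimes_j\alpha_{g(j)}.
\end{equation}

Let $L_1,L_2,L_3$ be weighted sets of total weight $n$, and put
$I=L_1\sqcup L_2\sqcup L_3$. An {\em $I$-triple} is a triple ${\bf m}$
together with bijections of $L_1,L_2,L_3$ with $L(m_1,m_2)$,
$L(m_2,m_3)$, $L(m_1,m_3)$ respectively. We write $i\in C$ if the loop
labelled by $i$ lies in the component $C$.

\begin{lemma}\label{lem:model}
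\begin{enumerate}
\item[{\rm (i)}] If $X$ is toric, then $\Psi\Phi={\rm Id}$ and
$\Phi\Psi=\Av$.
\item[{\rm (ii)}] Let $X$ be any surface, let $\alpha_i\in H^*(X)$,
$i\in I$, have even degree, and let
$x_j=\fa_{L_j}(\otimes_{i\in L_j}\alpha_i)$. Then
$\int_{\Xn}\Psi(\Phi x_1\star\Phi x_2)\,x_3$ equals
\begin{equation}\label{eq:triple}
\frac{(-1)^n\prod_{i\in I}k_i}{(2n)!}\sum_{I\text{\rm -triples}}\
\prod_{C}\Big(-2\int_Xw(C)\prod_{i\in C}\alpha_i\Big).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By (\ref{eq:stab}), there are $(2n)!/\prod_i2k_i$ pairs $(m,m')$
equipped with a bijection $L(m,m')\to L$. So (\ref{eq:Phia}) and
(\ref{eq:Psi}) show that $\Psi\Phi$ fixes every
$\fa_L(\otimes\alpha_i)$. If $f$ has the single nonzero component
$f(m,m')=\otimes\alpha_i$, then by (\ref{eq:Phia}),
$$
(\Phi\Psi f)(\bar m,\bar m')=\frac{\prod_i2k_i}{(2n)!}
\sum_{g:L(\bar m,\bar m')\overset{\sim}{\to}L(m,m')}\
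\bigotimes_j\alpha_{g(j)}.
$$
This is $(\Av f)(\bar m,\bar m')$, again by (\ref{eq:stab}).

(ii) By (\ref{eq:Phi}) and (\ref{eq:Psi}),
$$
\int_{\Xn}\Psi(f)\,x_3=\frac{(-1)^n}{(2n)!}\sum_{m_1,m_3}
(-2)^{\ell(m_1,m_3)}\int_{X^{L(m_1,m_3)}}f(m_1,m_3)\,(\Phi x_3)(m_1,m_3).
$$
Substitute (\ref{eq:prod}) for $f=\Phi x_1\star\Phi x_2$. The powers of
$-2$ combine to $(-2)^{|\pi({\bf m})|}$. The projection formula for
$\kappa$ and (\ref{eq:Phia}) now give (\ref{eq:triple}).
\end{proof}

\section{\bf The isomorphism of rings}
\label{sec:isom}

\subsection{The affine plane and Jack polynomials}

Let $T$ act on $\C^2$ with tangent weights $t_1,t_2$ at the origin. In
this subsection $c_1=t_1+t_2$ and $c_2=t_1t_2$. Put
$$u=-t_2,\qquad 1+b=-t_1/t_2 .$$
Let $J_\eta=\sum_\la\theta_\la(\eta)p_\la$ be the integral Jack
polynomial with parameter $1+b$, expanded in power sums. Its squared
norm is
$$
j_\eta=\prod_{\square\in\eta}\big((1+b)a+l+1\big)\big((1+b)(a+1)+l\big),
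$$
where $a$ and $l$ are the arm and leg lengths of $\square$ \cite{Mac}.
For $\la=(1^{r_1}2^{r_2}\cdots)$ let $z_\la=\prod_kk^{r_k}r_k!$, and
let $\fa_\la=\prod_i\fq_{\la_i}(1)\vac$ in equivariant cohomology.

The fixed points of $(\C^2)^{[n]}$ are indexed by the partitions
$\eta\vdash n$. The class of the fixed point $\eta$ is obtained from
$t_2^nJ_\eta$ by substituting $t_1\fq_k(1)$ for $p_k$ and applying the
result to $\vac$ \cite{Na2, LQW3} (also cf. \cite{CO}). The
equivariant form of (\ref{eq:pair}) and the standard formula for the
tangent weights give
\begin{equation}\label{eq:restr}
\fa_\la|_\eta=z_\la\,u^{n-\ell(\la)}\,\theta_\la(\eta),\qquad
e_T\big(T_\eta(\C^2)^{[n]}\big)=(-1)^nu^{2n}j_\eta.
\end{equation}

Goulden and Jackson \cite{GJ1} define $h_{\la\mu\nu}(b)$ by the
following identity in three sets of power sums $p,p',p''$:
\begin{equation}\label{eq:GJ}
\log\sum_\eta\frac{J_\eta(p)J_\eta(p')J_\eta(p'')}{j_\eta}
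=\sum_{n\ge1}\ \sum_{\la,\mu,\nu\vdash n}
\frac{h_{\la\mu\nu}(b)}{n(1+b)}\,p_\la p'_\mu p''_\nu.
\end{equation}
We use two known results.
\begin{enumerate}
\item[(a)] $h_{\la\mu\nu}(b)$ is a polynomial in $b$ \cite{DF}.
\item[(b)] $h_{\la\mu\nu}(1)$ is the number of rooted hypermaps of type
$(\la,\mu,\nu)$ on all closed $2$-manifolds, and $h_{\la\mu\nu}(0)$ is
the number of orientable ones \cite{GJ1, GJ2}. In our terms,
$(2n-1)!\,h_{\la\mu\nu}(1)$ is the number of connected triples of
matchings of that type, and $(2n-1)!\,h_{\la\mu\nu}(0)$ is the number
of those with $S({\bf m})$ orientable.
\end{enumerate}

Put $d=n+2-\ell(\la)-\ell(\mu)-\ell(\nu)$ and
$H_{\la\mu\nu}=u^d\,h_{\la\mu\nu}(b)$. Let $B_{\la\mu\nu}$ be the
equivariant integral of $\fa_\la\fa_\mu\fa_\nu$ over $(\C^2)^{[n]}$.
By localization and (\ref{eq:restr}),
$$
B_{\la\mu\nu}=(-1)^nz_\la z_\mu z_\nu\,u^{d-2}
\sum_{\eta\vdash n}
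\frac{\theta_\la(\eta)\theta_\mu(\eta)\theta_\nu(\eta)}{j_\eta}.
$$
The exponent $d-2$ is additive under unions of partitions, and
$t_1t_2=-(1+b)u^2$. So (\ref{eq:GJ}) becomes
\begin{equation}\label{eq:log}
\log\sum_{n\ge0}\ \sum_{\la,\mu,\nu\vdash n}B_{\la\mu\nu}\,
\frac{p_\la p'_\mu p''_\nu}{z_\la z_\mu z_\nu}
=\sum_{n\ge1}\ \sum_{\la,\mu,\nu\vdash n}
\frac{(-1)^{n-1}H_{\la\mu\nu}}{n\,t_1t_2}\,p_\la p'_\mu p''_\nu.
\end{equation}

\begin{lemma}\label{lem:key}
We have $H_{\la\mu\nu}\in\Q[c_1,c_2]$, and
\begin{equation}\label{eq:key}
H_{\la\mu\nu}\equiv\frac1{(2n-1)!}\sum_{\bf m}w\big(S({\bf m})\big)
\pmod{c_1(2c_1^2+c_2)},
\end{equation}
where ${\bf m}$ runs over the connected triples of type
$(\la,\mu,\nu)$.
\end{lemma}

\begin{proof}
By (a), $H_{\la\mu\nu}$ lies in $\Q[t_1,t_2,t_2^{-1}]$. Interchanging
the coordinates of $\C^2$ preserves the classes $\fa_\la$. So the left
side of (\ref{eq:log}), and hence $H_{\la\mu\nu}$, is symmetric in
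$t_1,t_2$. Thus $H_{\la\mu\nu}$ is a symmetric polynomial, homogeneous
of degree $d$.

By (\ref{eq:genus}), every $S({\bf m})$ in (\ref{eq:key}) has Euler
genus $d$. On the line $(t_1,t_2)=(u,-u)$ we have $b=0$, $c_1=0$ and
$-c_1^2-c_2=u^2$. There an orientable $S({\bf m})$ has weight $u^d$,
and a non-orientable one has weight $0$, since then $d\ge1$. On the
line $(t_1,t_2)=(2u,-u)$ we have $b=1$, $c_1=u$ and $-c_1^2-c_2=u^2$.
There every $S({\bf m})$ has weight $u^d$.

By (b), the two sides of (\ref{eq:key}) agree on both lines. By
symmetry they also agree on the line $2t_1+t_2=0$. Their difference is
therefore divisible by
$$(t_1+t_2)(t_1+2t_2)(2t_1+t_2)=c_1(2c_1^2+c_2).\qedhere$$
\end{proof}

\subsection{Toric surfaces}

\begin{proposition}\label{prop:toric}
Let $X$ be toric. In the notation of Lemma~{\rm\ref{lem:model}~(ii)},
the integral $\int_{\Xn}x_1x_2x_3$ equals {\rm(\ref{eq:triple})}.
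Consequently, $xx'=\Psi(\Phi x\star\Phi x')$ for all
$x,x'\in H^*(\Xn)$.
\end{proposition}

\begin{proof}
Call a subset $J\subset I$ {\em balanced} if the three sets
$J\cap L_j$ have the same total weight $n_J$. In that case let
$(\la,\mu,\nu)$ be their types, put $B(J)=B_{\la\mu\nu}$, and put
$$
P(J)=(-1)^{n_J-1}\,\frac{z_\la z_\mu z_\nu}{n_J}\,H_{\la\mu\nu}
\qquad(J\ne\emptyset).
$$
If $J$ is not balanced, put $B(J)=P(J)=0$.

Exponentiate (\ref{eq:log}). For each $i\in J$ apply to it the
operator $k_i\,\partial/\partial p_{k_i}$, in the set of variables
corresponding to the $L_j$ containing $i$. Setting all the variables
equal to zero, we obtain
\begin{equation}\label{eq:cum}
B(J)=\sum_{\pi}\ \prod_{J'\in\pi}\frac{P(J')}{t_1t_2},
\end{equation}
where $\pi$ runs over the partitions of the set $J$.

Lift the $\alpha_i$ to equivariant classes. For $x\in X^T$ let
$t_1(x),t_2(x)$ be the tangent weights, so that
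$$\alpha_i=\sum_x\alpha_i|_x\,\frac{[x]}{t_1(x)t_2(x)}.$$
The operator $\fq_k([x])$ changes a subscheme only at $x$. Thus the
localized equivariant cohomology of $\bigsqcup_n\Xn$ is the tensor
product over $x\in X^T$ of that of $\bigsqcup_n(\C^2)^{[n]}$, and
$\fq_k(\alpha_i)$ is the sum over $x$ of the operators
$\alpha_i|_x\,\fq_k(1)$ acting on the factor $x$. The equivariant
integral of $x_1x_2x_3$ is therefore
$$
\sum_{f:I\to X^T}\ \prod_{i\in I}\alpha_i|_{f(i)}\
\prod_{x\in X^T}B\big(f^{-1}(x)\big)\big|_{t_1=t_1(x),\,t_2=t_2(x)}.
$$
Insert (\ref{eq:cum}) and apply the localization formula on $X$ to
each block. Each $P(J)$ is a polynomial in $c_1,c_2$ by
Lemma~\ref{lem:key}, so we may pass to ordinary cohomology:
\begin{equation}\label{eq:blocks}
\int_{\Xn}x_1x_2x_3=\sum_{\pi}\ \prod_{J\in\pi}
\int_XP(J)\prod_{i\in J}\alpha_i,
\end{equation}
where $\pi$ now runs over the partitions of $I$.

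The class $c_1(2c_1^2+c_2)$ vanishes in $H^*(X)$ for degree reasons.
Also, $z_\la z_\mu z_\nu$ is the product of $\prod_{i\in J}k_i$ with
the number of ways to make a triple of type $(\la,\mu,\nu)$ into a
$J$-triple. So (\ref{eq:key}) gives, for balanced $J$,
$$
P(J)=\frac{(-1)^{n_J}\prod_{i\in J}k_i}{(2n_J)!}
\sum_{\text{connected $J$-triples}}-2\,w\big(S({\bf m})\big)
\quad\text{in }H^*(X).
$$
An $I$-triple amounts to three choices: a partition $\pi$ of $I$ into
balanced blocks, a distribution of the $2n$ points among the blocks,
and a connected $J$-triple for each $J\in\pi$. The number of
distributions is $(2n)!/\prod_J(2n_J)!$. Hence (\ref{eq:blocks}) is
equal to (\ref{eq:triple}).

The last statement follows from Lemma~\ref{lem:model}~(ii) and
Poincar\'e duality, since the classes $\fa_L(\otimes\alpha_i)$ span
$H^*(\Xn)$.
\end{proof}

\subsection{An isomorphism for arbitrary surfaces}

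\begin{theorem}\label{th:main}
Let $X$ be a connected smooth projective complex surface. The map
$$\Phi:\big(H^*(\Xn),\cup\big)\longrightarrow\big(\cA_n(X),\star\big)$$
is an isomorphism of graded rings, with inverse $\Psi$. The same
correspondences give an isomorphism
$\mathfrak h(\Xn)\cong\mathfrak A_n(X)$ of algebra objects in the
category of rational Chow motives. In particular, there is a ring
isomorphism
$$
\CH^*(\Xn)\cong\Big(\bigoplus_{m,m'}
\CH^{*-n+\ell(m,m')}\big(X^{L(m,m')}\big)\Big)^{S_{2n}},
$$
where the product on the right is given by {\rm(\ref{eq:prod})}.
\end{theorem}

\begin{proof}
We have $\Psi\circ\Av=\Psi$ and $\Av\circ\Phi=\Phi$, because the
$\gamma_L$ are compatible with bijections. It therefore suffices to
prove three identities of correspondences modulo rational equivalence:
\begin{align}
\Phi\Psi&=\Av,\label{eq:id1}\\
\Psi\Phi&={\rm Id},\label{eq:id2}\\
\Psi(f)\cdot\Psi(g)&=\Psi(\Av f\star\Av g).\label{eq:id3}
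\end{align}
For toric surfaces they hold as identities of maps on cohomology, by
Lemma~\ref{lem:model}~(i) and Proposition~\ref{prop:toric}. In that
case Chow groups coincide with cohomology, so by the K\"unneth formula
they hold as identities of correspondences.

The components of $\Phi\Psi$ are multiples of the classes
$\langle\gamma_L,\gamma_{L'}\rangle$. These are universal, by
Proposition~\ref{prop:reduce}~(i) and Lemma~\ref{lem:egl}. The
components of $\Av$ are combinations of graphs of permutations, so
they are universal too. Now (\ref{eq:id1}) follows from
Lemma~\ref{lem:detect}.

Let $D=\Psi\Phi-{\rm Id}$, and let $u_s,v_s$ be as in
Lemma~\ref{lem:diag}. The class $D\circ u_s$ on $\Xn\times X^{J_s}$ is
tautological, by Lemma~\ref{lem:egl} and
Proposition~\ref{prop:reduce}~(i). It vanishes for toric surfaces,
hence for $X$ by Proposition~\ref{prop:reduce}~(ii). Thus
$D=\sum_sD\circ u_s\circ v_s^t=0$, which is (\ref{eq:id2}).

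The components of both sides of (\ref{eq:id3}) are classes on
$\Xn\times X^L\times X^{L'}$. On the left they are multiples of
$\gamma_L\cdot\gamma_{L'}$. On the right they are sums of compositions
of the classes $\gamma_{L''}$ with the universal correspondences
defining $\Av$ and $\star$. Both sides are therefore tautological, and
(\ref{eq:id3}) follows from Proposition~\ref{prop:reduce}~(ii).
\end{proof}

\begin{remark}
For $n=2$ there are three matchings. The boundary divisor
$E=\fq_2(1)\vac$ satisfies $\Phi(E)(m,m')=2$ for $m\ne m'$, and
$\Phi(E)(m,m)=0$. Three distinct matchings form a projective plane,
and a triple $(m,m',m)$ forms a sphere. So (\ref{eq:prod}) gives
$$
\Phi(E^2)(m,m')=-4K_X\quad(m\ne m'),\qquad\Phi(E^2)(m,m)=-4[\Delta].
$$
This agrees with the description of $X^{[2]}$ as a quotient of the
blow-up of $X\times X$ along the diagonal.
\end{remark}

\begin{remark}
Suppose that $K_X=0$ in $H^2(X)$. Then only orientable manifolds
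contribute to (\ref{eq:triple}). The factor $2$ for each component
counts the bipartitions of the graph, and three matchings between the
two halves are three bijections. So (\ref{eq:triple}) becomes a sum
over the solutions of $\sigma_1\sigma_2\sigma_3=1$ in $S_n$, in which
an orbit of genus $g$ contributes $(-c_2)^g$. This is the description
of Lehn and Sorger \cite{LS2}.
\end{remark}

\begin{remark}\label{rem:b}
The $b$-conjecture \cite{GJ1} asserts that $h_{\la\mu\nu}(b)$ has
nonnegative integer coefficients; see \cite{CD} for important special
cases and \cite{Mo} for a refinement. Lemma~\ref{lem:key} determines
$h_{\la\mu\nu}$ only for $d\le2$. For $d=2$, let
$N^{\rm tor}_{\la\mu\nu}$ and $N^{\rm Kl}_{\la\mu\nu}$ be the numbers
of rooted hypermaps of type $(\la,\mu,\nu)$ on the torus and on the
Klein bottle. Then
$$
h_{\la\mu\nu}(b)=N^{\rm tor}_{\la\mu\nu}(1+b)
+\big(N^{\rm Kl}_{\la\mu\nu}-N^{\rm tor}_{\la\mu\nu}\big)b^2 .
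$$
So the conjecture for $d=2$ is the inequality
$N^{\rm Kl}_{\la\mu\nu}\ge N^{\rm tor}_{\la\mu\nu}$, which we do not
prove. Proposition~\ref{prop:int} gives positivity in terms of $c_1$
and $-c_1^2-c_2$. This is weaker than positivity in terms of $c_1$ and
$-c_2$.
\end{remark}

\section{\bf Generating functions of intersection numbers}
\label{sec:inter}

\subsection{Triple intersections of the strata}

In this section $X$ is connected. Write $K^2=\int_Xc_1^2$ and
$\chi=\chi(\cO_X)$. By Noether's formula, the weight of the torus has
degree $-12\chi$.

For $\la\vdash n$, let $Z_\la\subset\Xn$ be the closure of the locus
of subschemes supported at $\ell(\la)$ distinct points with
multiplicities $\la_1,\la_2,\ldots$. Put
$$
D_\la=\frac{[Z_\la]}{\prod_i\la_i}
=\frac1{z_\la}\prod_i\fq_{\la_i}(1)\vac .
$$
We keep the notation of Remark~\ref{rem:b}, with
$N^{\rm tor}_{\la\mu\nu}=N^{\rm Kl}_{\la\mu\nu}=0$ when $d\ne2$.

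\begin{corollary}\label{cor:strata}
We have
\begin{multline*}
\sum_{n\ge0}(-1)^n\sum_{\la,\mu,\nu\vdash n}p_\la p'_\mu p''_\nu
\int_{\Xn}D_\la D_\mu D_\nu\\
=\exp\Big(\sum_{n\ge1}\ \sum_{\la,\mu,\nu\vdash n}
\frac{12\chi\,N^{\rm tor}_{\la\mu\nu}-K^2N^{\rm Kl}_{\la\mu\nu}}{n}\,
p_\la p'_\mu p''_\nu\Big).
\end{multline*}
\end{corollary}

\begin{proof}
By Theorem~\ref{th:main} and Lemma~\ref{lem:model}~(ii),
$$
(-1)^n\int_{\Xn}D_\la D_\mu D_\nu
=\frac1{(2n)!}\sum_{\bf m}\ \prod_C\Big(-2\int_Xw(C)\Big),
$$
summed over all the triples of type $(\la,\mu,\nu)$. The factor
$-2\int_Xw(C)$ is $24\chi$ for a torus, $-2K^2$ for a Klein bottle,
and $0$ otherwise. The numbers of connected triples forming a torus
and a Klein bottle are $(2n-1)!\,N^{\rm tor}_{\la\mu\nu}$ and
$(2n-1)!\,N^{\rm Kl}_{\la\mu\nu}$. The exponential formula completes
the proof.
\end{proof}

\subsection{Three infinite products}

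When $a$ divides $n$, write $D_a^{[n]}$ for the class $D_\la$ with
$\la=(a,\ldots,a)\vdash n$.

\begin{theorem}\label{th:eta}
Let $(a_1,a_2,a_3)$ be one of $(3,3,3)$, $(2,4,4)$ and $(2,3,6)$, and
let $r=a_3$. For every connected smooth projective surface $X$,
$$
\sum_{N\ge0}(-1)^{rN}q^N\int_{X^{[rN]}}
D^{[rN]}_{a_1}D^{[rN]}_{a_2}D^{[rN]}_{a_3}
=\prod_{k\ge1}(1-q^k)^{K^2-12\chi/r}.
$$
\end{theorem}

\begin{proof}
In Corollary~\ref{cor:strata} set all the variables other than
$p_{a_1},p'_{a_2},p''_{a_3}$ equal to zero. The remaining types have
$n=rN$ and $d=2$. Let $\sigma_1(N)$ be the sum of the divisors of $N$.
Since
$$\sum_{N\ge1}\frac{\sigma_1(N)}Nq^N=-\sum_{k\ge1}\log(1-q^k),$$
it suffices to show that $N^{\rm tor}=\sigma_1(N)$ and
$N^{\rm Kl}=r\sigma_1(N)$ for these types.

Let $W$ be the group generated by the reflections in the sides of a
Euclidean triangle with angles $\pi/a_1,\pi/a_2,\pi/a_3$. Then
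$W=\Lambda\rtimes W_0$, where $\Lambda\cong\Z^2$ is the translation
lattice and $W_0$ is a dihedral group of order $2r$. A connected
triple of the given type is a transitive action of $W$ on $2n$ points
in which the stabilizers of the three vertices of the triangle act
freely. Every finite subgroup of $W$ is conjugate into one of these
stabilizers. So rooted hypermaps correspond to torsion-free subgroups
$G\subset W$ of index $2n=2rN$. The manifold is orientable exactly
when $G$ preserves orientation.

A nontrivial rotation in $W$ has finite order. Hence the image of $G$
in $W_0$ is either trivial or generated by one of the $r$ reflections
$s\in W_0$. In the first case $G$ is a sublattice of $\Lambda$ of
index $N$, and there are $\sigma_1(N)$ of these.

In the second case put $\Lambda^-=\Lambda\cap\ker(1+s)$. The
homomorphism
$$
\Lambda\rtimes\langle s\rangle\to\Lambda/\Lambda^-\cong\Z,\qquad
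(v,s^i)\mapsto v,
$$
has kernel $\Lambda^-\rtimes\langle s\rangle$, in which every element
outside $\Lambda^-$ has order two. So $G$ meets the kernel in
$k\Lambda^-$ and has image $j\Z$, for some $j,k\ge1$. It is generated
by $k\Lambda^-$ and an element $(v,s)$, where $v$ maps to $j$ and is
determined modulo $k\Lambda^-$.

Conversely, each of the $k$ choices of $v$ gives a torsion-free
subgroup of index $2rjk$ in $W$. Thus each reflection $s$ accounts for
$\sum_{jk=N}k=\sigma_1(N)$ subgroups, and
$N^{\rm Kl}=r\sigma_1(N)$.
\end{proof}

\begin{remark}
The coefficient of $q$ in the case $(3,3,3)$ gives
$$\int_{X^{[3]}}[Z_{(3)}]^3=27(K^2-4\chi)=9\int_X(2c_1^2-c_2).$$
This can be checked directly on the affine plane. There $\fa_{(3)}$
restricts to $6t_1^2$, $3t_1t_2$ and $6t_2^2$ at the three fixed
points, and localization gives $9(2c_1^2-c_2)/t_1t_2$.
\end{remark}

\end{document}
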